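\documentclass[11pt]{article}
\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf R}
\newcommand{\T}{\mathbf T}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\PP}{\mathfrak P}
\newcommand{\CA}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\CD}{\mathcal D}
\newcommand{\CF}{\mathcal F}
\newcommand{\CH}{\mathcal H}
\newcommand{\CI}{\mathcal I}
\newcommand{\CK}{\mathcal K}
\newcommand{\CP}{\mathcal P}
\newcommand{\CR}{\mathcal R}
\newcommand{\CT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
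\newcommand{\TV}{\mathrm{TV}}
\newcommand{\scal}[1]{\langle #1\rangle}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\dist}{dist}

\title{The strong Feller property for singular stochastic PDEs\\ with degenerate noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the dynamical $\Phi^4_3$ and $P(\Phi)_2$ models and the coupled KPZ equations, driven by $\chi(x)\xi$ with $\xi$ space-time white noise and $\chi$ smooth, are strong Feller if and only if $\chi$ is not identically zero. For scalar generalised KPZ equations with an arbitrary smooth noise coefficient $\sigma(x,u)$, the transition probabilities are continuous in total variation at every initial condition along which $\sigma$ does not vanish identically. Solutions are allowed to blow up.
\end{abstract}

\tableofcontents

\section{Introduction}

A Markov operator is \emph{strong Feller} if it turns bounded measurable functions into continuous ones. For a finite-dimensional diffusion this does not require noise in every direction, since the drift can spread it. For a parabolic stochastic PDE the corresponding question is whether noise acting in one part of space is enough. In the linear case the strong Feller property is equivalent to null controllability \cite{DZ}, and the heat equation can be controlled from any open set \cite{LR,FI}, so the answer is yes.

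For singular equations, the general result is due to Hairer and Mattingly \cite[Thms~3.2 and~4.8]{HM}. It gives the strong Feller property for a large class of equations solved by regularity structures, without any a priori bound, provided that the noise coefficient is invertible at every point and in every state \cite[Ass.~11]{HM}. The aim of this article is to replace ``every'' by ``one''. We consider
\begin{equation}\label{e:SPDE}
\partial_t u=\Delta u+f(u,\nabla u)+\sigma(x,u)\,\xi\;,\qquad x\in\T^d\;,\quad u\in\R^n\;,
\end{equation}
with $\sigma$ smooth. We assume that either the equation is scalar, in which case $\sigma$ is otherwise arbitrary, or $\sigma=\chi(x)G(u)$ with $\chi$ scalar and $G(u)$ a surjective matrix. Our main result is the following.
\begin{quote}
\emph{The transition probabilities of \eqref{e:SPDE} are continuous in total variation at every initial condition $u_0$ such that $\sigma(x,u_0(x))\neq0$ for at least one $x$.}
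\end{quote}
Theorem~\ref{t:RS} proves this under structural assumptions on the equation. Theorem~\ref{t:examples} verifies them for generalised KPZ equations, for polynomial nonlinearities in $d=2$ and for cubic ones in $d=3$, which includes every example in \cite{HM}. For instance, the $\Phi^4_3$ dynamic is strong Feller when the noise is confined to an arbitrarily small ball. The condition on $u_0$ cannot be dropped, see Section~\ref{s:sharp}.

The proof in \cite{HM} compensates a change of initial condition by an adapted shift of the noise. Two obstacles arise when the noise is degenerate. The first is that controls for the linearised equation depend on the future of its coefficients, so Girsanov's theorem does not apply. (For a stochastic heat equation in which no adapted localised null control exists, see \cite{HL}.) We freeze the driving noise, add a very small independent smooth noise to it, and shift only the latter. The shift may then depend on the frozen noise in any way at all. The price is an error in the compensation, which we remove by iterating on shrinking time intervals.

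The second obstacle is that Carleman estimates do not cover the linearisation of \eqref{e:SPDE}, whose coefficients are renormalised distributions. However, each singular term carries as a factor $\sigma$ or one of its derivatives. Where $\sigma$ is nearly flat, these terms are negligible. Elsewhere, we trade them for bounded sources which the noise can cancel at polynomial cost. What is left is a control problem with bounded coefficients.

\begin{remark}
We do not treat systems for which $\sigma$ has non-zero but deficient rank, nor linear parts other than the Laplacian. We make no claim about uniqueness of the invariant measure.
\end{remark}

Let us discuss related work. Further results on the strong Feller property and its consequences for singular equations are in \cite{TW,ZZ,HS,Bailleul}, all with noise acting everywhere. For non-singular equations, \cite{EH} allows finitely many unforced Fourier modes, and \cite{SZ} treats a multiplicative noise which vanishes at the barriers of a singular potential. For spatially localised white noise, Liu, Xiang and Zhang \cite{LXZ} prove exponential mixing for the one-dimensional Allen--Cahn equation, and Liu and Xiang \cite{LXb} give a criterion for semilinear equations which allows finite-dimensional noise. Both obtain the weaker \emph{asymptotic} strong Feller property of \cite{HM06}. The strong Feller result of \cite{LXa} concerns the linear heat equation. To our knowledge, the strong Feller property under localised noise is new even for the Allen--Cahn equation.

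Several of our tools have a history. Couplings built from anticipating controls of the linearised equation go back to Shirikyan \cite{Shi} and Kuksin, Nersesyan and Shirikyan \cite{KNS}, who use transformations of measures to prove mixing for bounded noise. Iteration on shrinking time intervals is the device of Lebeau and Robbiano \cite{LR}. The positivity argument of Lemma~\ref{l:positive} follows \cite{Mueller,CFG}.

Sections~\ref{s:setup} and~\ref{s:SF} contain an abstract criterion for continuity in total variation. Section~\ref{s:RS} verifies it for singular SPDEs, and Section~\ref{s:examples} treats the examples. The appendix proves the classical control estimate in the form that we need.

\section{Abstract setup}\label{s:setup}

Let $U$ be a separable Banach space and let $\bar U=U\cup\{\dagger\}$, where the isolated point $\dagger$ records blow-up. We work with times in $[0,1]$, which is only a normalisation. Fix an integer $\ell\ge d+3$ and consider the Sobolev spaces of shifts
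\[
\CH=H_0^{\ell}\big((0,1)\times\T^d,\R^{n'}\big)\;,\qquad \CK=H_0^{\ell+d+1}\big((0,1)\times\T^d,\R^{n'}\big)\;.
\]
Elements of $\CH$ are continuously differentiable, and the inclusion $\CK\subset\CH$ is Hilbert--Schmidt. For a time interval $I$, let $\CK(I)\subset \CK$ consist of the functions vanishing outside $I$, and let $w_I$ be the centred Gaussian element of $\CH$ with Cameron--Martin space $\CK(I)$. With $C_0$ independent of $I$, one has
\begin{equation}\label{e:gauss}
\E\|w_I\|_\CH^2\le C_0\;,\qquad \|\Law(w_I+k)-\Law(w_I)\|_\TV\le\|k\|_\CK\quad\text{for }k\in\CK(I)\;.
\end{equation}

We are given a probability space $(\Omega,\P)$ and jointly measurable maps
\[
\Phi_{s,t}\colon\bar U\times\CH\times\Omega\to\bar U\;,\qquad 0\le s\le t\le1\;.
\]
One should think of $\Phi_{s,t}(u,h,\omega)$ as the solution driven by $\omega+h$. We usually omit $\omega$. We assume that $\dagger$ is absorbing, that $\Phi_{s,t}(u,h)$ depends only on the restriction of $h$ to $[s,t]$, and that $\Phi_{r,t}(\Phi_{s,r}(u,h),h)=\Phi_{s,t}(u,h)$. The law of $\Phi_{0,t}(u,0)$ is denoted by $\PP_t(u,\cdot)$. Our only assumption on the law of the noise is the following.

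\begin{assumption}\label{a:shift}
There is a constant $C$ such that, for all $u$, $t$ and $h\in\CH$,
\[
\|\Law\Phi_{0,t}(u,h)-\PP_t(u,\cdot)\|_\TV\le C\|h\|_\CH\;.
\]
\end{assumption}

\subsection{Differentiability and approximate compensation}

Fix $u_0\in U$ and write $u^h_s=\Phi_{0,s}(u_0,h)$. Suppose that we are given an exponent $M\ge1$, a random time $T_*\in(0,1]$ and, for each $T\in(0,1]$, a deterministic $h_T\in\CH$ supported in $(0,T/2)$ with $\|h_T\|_\CH\le1$. The next two assumptions are required for almost every $\omega$ and every $T\le T_*(\omega)$, with a constant $C$ that may depend on $\omega$ and $T$.

\begin{assumption}\label{a:diff}
For $0\le s\le t\le T$ and $\|h\|_\CH\le2$, one has $u^h_s\in U$ and the map
\[
(v,k)\mapsto\Phi_{s,t}(u^h_s+v,h+k)\;,\qquad \|v\|_U+\|k\|_\CH\le1\;,
\]
is $U$-valued and Fr\'echet differentiable. Its derivative is bounded by $C$ and is $C$-Lipschitz.
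\end{assumption}

We write the derivative at the origin as $S^h_{s,t}v+A^h_{s,t}k$. For $I=[s,t]$ and $\eps\in(0,1)$, we call $h$ \emph{$(I,\eps)$-good} if
\[
\sup_{\|v\|_U\le1}\inf\Big\{\|S^h_{s,t}v+A^h_{s,t}k\|_U\,:\,k\in\CK(I),\ \|k\|_\CK\le\big(e^{C/|I|}/\eps\big)^M\Big\}\le\eps\;.
\]
By separability, this is a Borel condition on $h$.

\begin{assumption}\label{a:control}
For all $I\subset[T/2,T]$, $\eps\in(0,1)$ and $\|h\|_\CH\le1$, the set of $r\in[-1,1]$ such that $h+rh_T$ is not $(I,\eps)$-good has Lebesgue measure at most $C\eps$.
\end{assumption}

\begin{remark}
This replaces \cite[Ass.~5]{HM}. The compensating shift does not have to be exact, adapted, or continuous in $\omega$. The parameter $r$ is needed only when the set where the noise vanishes depends on the solution.
\end{remark}

\section{Strong Feller property}\label{s:SF}

Throughout this section, Assumptions~\ref{a:shift}--\ref{a:control} are in force.

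\subsection{A compensating shift for an auxiliary noise}

Fix $T\in(0,1]$. For small $\delta>0$ and $j\ge1$, set
\[
\theta=\frac1{16M}\;,\qquad t_j=\frac{jT}{j+1}\;,\qquad I_j=[t_j,t_{j+1}]\;,\qquad \delta_j=\delta^{(1+\theta)^{j-1}}\;.
\]
Since $|I_j|^{-1}$ grows only quadratically, one has for all $c,C>0$
\begin{equation}\label{e:sum}
\lim_{\delta\to0}\sum_{j\ge1}e^{C/|I_j|}\delta_j^c=0\;.
\end{equation}
On a second probability space $(\Omega',\P')$, take independent random variables $r,w_1,w_2,\ldots$, with $r$ uniform on $[-\delta^\theta,\delta^\theta]$ and $w_j$ distributed as $w_{I_j}$. Define
\[
Z_j=rh_T+\sum_{i<j}\delta_i^{1/2}w_i\;,\qquad Z=\lim_{j\to\infty}Z_j\;.
\]
The law of $Z$ does not involve $\omega$, and $\E'\|Z\|_\CH\to0$ as $\delta\to0$.

\begin{proposition}\label{p:shift}
Fix $\omega$ with $T\le T_*(\omega)$. For $\bar u_0$ close to $u_0$, let $\delta=\|\bar u_0-u_0\|_U^{1/2}$. There is an $\CH$-valued random variable $\bar Z$ on $\Omega'$, vanishing after time $T$, such that as $\bar u_0\to u_0$,
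\[
\|\Law\bar Z-\Law Z\|_\TV\to0\;,\qquad \P'\big(\Phi_{0,T}(\bar u_0,\bar Z)=\Phi_{0,T}(u_0,Z)\big)\to1\;.
\]
\end{proposition}

\begin{proof}
We define $k_j\in\CK(I_j)$ recursively, as a measurable function of $(r,w_1,\ldots,w_{j-1})$. Given $k_1,\ldots,k_{j-1}$, set
\[
v_j=\Phi_{0,t_j}\Big(\bar u_0,Z_j+\sum_{i<j}k_i\Big)-\Phi_{0,t_j}(u_0,Z_j)\;.
\]
Let $k_j$ be the first term of a fixed dense sequence in $\CK(I_j)$ such that
\begin{equation}\label{e:kj}
\|k_j\|_\CK<\delta_j^{5/6}\;,\qquad \big\|S^{Z_j}_{t_j,t_{j+1}}v_j+A^{Z_j}_{t_j,t_{j+1}}k_j\big\|_U<2\delta_j^{1+2\theta}\;.
\end{equation}
If there is no such term, or if these expressions are undefined, set $k_j=0$. Let $\bar Z=Z+\sum_jk_j$.

Conditionally on $(r,w_1,\ldots,w_{j-1})$, adding $k_j$ to $Z+\sum_{i<j}k_i$ amounts to shifting $w_j$ by the fixed element $\delta_j^{-1/2}k_j$. By \eqref{e:gauss}, this changes the law by at most $\delta_j^{1/3}$. Total variation is lower semicontinuous under weak convergence, so $\|\Law\bar Z-\Law Z\|_\TV\le\sum_j\delta_j^{1/3}$. This proves the first claim.

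Let $\mathcal G$ be the event that, for every $j$, one has $\|w_j\|_\CH\le\delta_j^{-1/4}$ and $Z_j$ is $(I_j,\delta_j^{2\theta})$-good. Applying Chebyshev's inequality, and then Assumption~\ref{a:control} conditionally on the $w_j$, we get for small $\delta$
\[
\P'(\mathcal G^c)\le C_0\sum_j\delta_j^{1/2}+C\delta^{-\theta}\sum_j\delta_j^{2\theta}\;,
\]
which tends to $0$ since $\delta_j\le\delta$.

We claim that on $\mathcal G$, and for $\delta$ small enough, $\|v_j\|_U\le\delta_j$ for every $j$. For $j=1$, Assumption~\ref{a:diff} gives $\|v_1\|_U\le C\delta^2\le\delta$. Suppose that the bound holds for $j$. Since $Z_j$ is good, the second inequality in \eqref{e:kj} has a solution of norm at most $e^{CM/|I_j|}\delta_j^{7/8}$. By \eqref{e:sum} this is smaller than $\delta_j^{5/6}$ for all $j$ when $\delta$ is small, so that $k_j$ does satisfy \eqref{e:kj}. Writing $g$ for the map of Assumption~\ref{a:diff} with $h=Z_j$ and $[s,t]=I_j$, we have
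\[
v_{j+1}=g(v_j,\delta_j^{1/2}w_j+k_j)-g(0,\delta_j^{1/2}w_j)\;.
\]
The two arguments differ by $O(\delta_j^{5/6})$ and both are of size $O(\delta_j^{1/4})$. Since $Dg$ is Lipschitz and $\theta<1/12$,
\[
\|v_{j+1}\|_U\le2\delta_j^{1+2\theta}+C'\delta_j^{13/12}\le\delta_j^{1+\theta}=\delta_{j+1}\;,
\]
which proves the claim. Finally, Assumption~\ref{a:diff} on $[t_j,T]$ shows that on $\mathcal G$
\[
\|\Phi_{0,T}(\bar u_0,\bar Z)-\Phi_{0,T}(u_0,Z)\|_U\le C\Big(\delta_j+\sum_{i\ge j}\|k_i\|_\CH\Big)\;.
\]
It remains to let $j\to\infty$.
\end{proof}

\subsection{Continuity of the transition probabilities}

\begin{theorem}\label{t:abstract}
Under Assumptions~\ref{a:shift}--\ref{a:control}, for every $t\in(0,1]$,
\[
\lim_{\bar u_0\to u_0}\|\PP_t(\bar u_0,\cdot)-\PP_t(u_0,\cdot)\|_\TV=0\;.
\]
\end{theorem}

\begin{proof}
Fix $T\le t$ and let $\nu(u,\omega)$ be the law of $\Phi_{0,t}(u,Z,\omega)$ under $\P'$, with $\delta$ as in Proposition~\ref{p:shift}. By Assumption~\ref{a:shift} and Fubini's theorem, the measure $\E\,\nu(u,\cdot)$ is within $C\E'\|Z\|_\CH$ of $\PP_t(u,\cdot)$, for every $u$. Both $Z$ and $\bar Z$ vanish after time $T$, so solutions that agree at time $T$ also agree at time $t$. Proposition~\ref{p:shift} therefore gives $\|\nu(\bar u_0,\omega)-\nu(u_0,\omega)\|_\TV\to0$ almost everywhere on $\{T_*\ge T\}$. By dominated convergence,
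\[
\limsup_{\bar u_0\to u_0}\|\PP_t(\bar u_0,\cdot)-\PP_t(u_0,\cdot)\|_\TV\le\P(T_*<T)\;,
\]
and we conclude by letting $T\to0$.
\end{proof}

\section{Application to singular SPDEs}\label{s:RS}

\subsection{The setting}

We use the notation of \cite{reg}. Distances and H\"older spaces on $\R\times\T^d$ are parabolic, and modelled distributions have $n$ components. Fix a regularity structure $\CT$ containing the polynomials $\bar\CT$, with an integration map $\CI$ of order $2$ that vanishes on $\bar\CT$, together with a random admissible model. Write $P$ for the heat kernel, $P_t$ for the heat semigroup, and $\CP$ for the operator on modelled distributions such that $\CR\CP=P\star\CR$.

We are given sectors $V$ and $\bar V$ containing $\bar\CT$. We assume that $V\subset\bar\CT\oplus\CT_{\ge\zeta}$, that $\bar V$ has regularity at least $\bar\eta$, and that $\CI$ maps $\bar V$ into $V$ up to terms of degree at least $\gamma$. The exponents satisfy
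\[
1<\gamma<2\;,\qquad \gamma-2<\eta\neq0\;,\qquad -2<\bar\eta<0\;,\qquad \eta\vee0<\beta<\min\{\zeta,1,2+\bar\eta\}\;.
\]
We also fix $\bar\gamma>0$ smaller than $\beta$, than $|\eta|$, and than every positive degree occurring in $\bar V$. The space $U$ is the closure of the smooth functions in $\CC^\eta(\T^d,\R^n)$. The space $\CD^{\gamma,\eta}_s$ is that of \cite[Def.~6.2]{reg} on $(s,t]\times\T^d$, with singularity at time $s$. Its elements are extended by zero to earlier times. For $y\in\CC^\gamma$, we write $Ly=y\one+\nabla y\cdot X$ for its Taylor lift.

We recall the facts that we need from \cite[Props~3.28 and~6.9, Thm~7.1, Lems~7.3 and~7.5]{reg}. There is $\kappa\in(0,1)$ such that, for $Q\in\CD_s^{\bar\gamma/2,\bar\eta}(\bar V)$,
\begin{equation}\label{e:schauder}
\|\CP Q\|_{\gamma,\eta}\lesssim(t-s)^\kappa\|Q\|_{\bar\gamma/2,\bar\eta}\;,\qquad \|P\star\CR Q\|_{\CC^\beta([s,t]\times\T^d)}\lesssim\|Q\|_{\bar\gamma/2,\bar\eta}\;,
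\end{equation}
and $P\star\CR Q$ vanishes at time $s$. The map $v\mapsto LP_{\cdot-s}v$ is bounded from $U$ to $\CD_s^{\gamma,\eta}$. For $W\in\CD_s^{\gamma,\eta}(V)$, the function $\CR W=\scal{\one,W}$ is $\beta$-H\"older away from time $s$, and $\eta$-H\"older up to time $s$ if $\eta>0$. Finally, the definition of $\CP$ shows that $\CP(g\one)=L(P\star g)$ for H\"older continuous $g$. It also shows that $\CR Q=0$ and $\CP Q=L(P\star\CR Q)$ on every open set where $Q$ vanishes.

The flow is given by $\Phi_{s,t}(u,h)=Y_t+(\CR W)(t)$, where $W\in\CD_s^{\gamma,\eta}(V)$ solves
\begin{equation}\label{e:FP}
W=\CP\big(F(W)+\sigma(x,\scal{\one,W})h\,\one\big)+LP_{\cdot-s}(u-Y_s)\;.
\end{equation}
Here $Y$ is a random element of $\CC([0,1],U)$, which accounts for an additive noise. If $\sigma$ depends on its second argument, we require $Y=0$ and $\eta>0$. The nonlinearity is a random map of the form $F(W)(z)=F(z,W(z))$, with $F(z,\cdot)\colon V_{<\gamma}\to\bar V_{<\bar\gamma}$ smooth.

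\begin{assumption}\label{a:F}
The map $F\colon\CD_s^{\gamma,\eta}(V)\to\CD_s^{\bar\gamma,\bar\eta}(\bar V)$ is differentiable. On bounded sets, $F$ and $DF$ are bounded and Lipschitz, uniformly in $s<t$.
\end{assumption}

By \cite[Thm~7.8, Prop.~7.11]{reg}, \eqref{e:FP} then has unique maximal solutions, which can be restarted at any time. Sending them to $\dagger$ at blow-up gives a flow as in Section~\ref{s:setup}.

\begin{assumption}\label{a:sigma}
The function $\sigma$ is smooth and one of the following holds.
\begin{enumerate}
\item[(I)] $\sigma(x,u)=\chi(x)G(u)$, with $\chi$ scalar and $G(u)\in\R^{n\times n'}$ surjective for every $u$.
\item[(II)] $n=n'=1$, $Y=0$, $\eta>0$, and the maps $\Phi_{s,t}(\cdot,h)$ preserve the pointwise order before blow-up. In this case we set $\chi=\sigma$ and $G=1$.
\end{enumerate}
\end{assumption}

We write $\chi(x,u)$ in both cases and set $\mu_m(x,u)=\max_{|k|\le m}|\partial^k\chi(x,u)|$, with derivatives taken in all variables. The last assumption says that the noise is the only source of singular terms.

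\begin{assumption}\label{a:flat}
There is a deterministic $m_0$ such that, for every solution $W$ of \eqref{e:FP}, every $z=(t,x)$ and every $q\in\bar\CT_{<\gamma}$, the non-polynomial part of $DF(z,W(z))q$ is bounded by $C|q|\,\mu_{m_0}(x,\scal{\one,W(z)})$. The constant $C$ depends only on $\omega$ and on a bound for $W(z)$.
\end{assumption}

\begin{theorem}\label{t:RS}
Under Assumptions~\ref{a:F}--\ref{a:flat}, Assumptions~\ref{a:diff} and~\ref{a:control} hold at every $u_0\in U$ such that $\chi(\cdot,u_0(\cdot))\not\equiv0$. If Assumption~\ref{a:shift} also holds, then $u\mapsto\PP_t(u,\cdot)$ is continuous in total variation at every such $u_0$, for every $t\in(0,1]$.
\end{theorem}

The second statement follows from the first and Theorem~\ref{t:abstract}. The rest of this section proves the first.

\subsection{The linearised equation}

By \eqref{e:schauder}, for every $R$ there are $T(R)>0$ and $R'$ with the following property. If $\|u\|_U\le R$, $\|h\|_\CH\le3$ and $t-s\le T(R)$, then the right hand side of \eqref{e:FP} is a $\frac12$-contraction on the ball of radius $R'$ in $\CD_s^{\gamma,\eta}$, and $\|\Phi_{s,t}(u,h)\|_U\le R'$. We use this first with $R=\|u_0\|_U+1$ and then with $R'+1$ in place of $R$, and let $T_*$ be the smaller of the two times. The right hand side of \eqref{e:FP} has a bounded Lipschitz derivative in $(W,u,h)$, hence so does its fixed point in $(u,h)$. The second bound in \eqref{e:schauder} transfers this to $(\CR W)(t)\in U$, uniformly in $s$ and $t$. This proves Assumption~\ref{a:diff}.

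In case (II), \eqref{e:schauder} also gives $\|u^h_t-P_tu_0\|_\infty\lesssim t^{\beta/2}$. After decreasing $T_*$, there is therefore in both cases a deterministic ball $B\subset\T^d$ such that
\begin{equation}\label{e:ball}
\chi(x,u^h_t(x))\text{ has a fixed sign and modulus at least }c>0\text{ on }[0,T_*]\times B\;,
\end{equation}
for all $\|h\|_\CH\le2$. In case (I) we take $h_T=0$. In case (II), $h_T$ is a non-zero smooth function of that same sign, supported in $(0,T/4)\times B$, with $\|h_T\|_\CH\le 1$.

From now on, we fix $\omega$ and $T\le T_*$. All constants may depend on them, but are uniform over $\|h\|_\CH\le2$, and we drop the index $h$. Let $W$ be the solution started from $u_0$ at time $0$, and let $\Psi(z)$ be the derivative at $W(z)$ of the expression under $\CP$ in \eqref{e:FP}. For every $s<T$, the operator $\Psi$ is bounded from $\CD_s^{\gamma,\eta}$ to $\CD_s^{\bar\gamma,\bar\eta}$ and $\CP\Psi$ has norm at most $\frac12$, since we can restart $W$ at time $s$. Moreover, $S_{s,t}v=(\CR J)(t)$, where $J=\CP\Psi J+LP_{\cdot-s}v$.

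Fix $\gamma'\in(\gamma,2)$ and $p<\infty$ such that $P\star$ maps $L^p$ to $\CC^{\gamma'}$. Given an interval $I=[s,t]$, consider sources $Q\in\CD^{\bar\gamma/2}(\bar V)$ and $g\in L^p$ supported in $I$. We call the solution of
\begin{equation}\label{e:linear}
J=\CP(\Psi J+Q)+L(P\star g)
\end{equation}
their \emph{response}, and write $(\CR J)(t)=\CA(Q)+\CA(g)$. Then $A_{s,t}k=\CA(\sigma k)$, where $\sigma$ is evaluated along the solution, and
\begin{equation}\label{e:Abound}
\|\CA(Q)\|_U\lesssim\|Q\|_{\bar\gamma/2}\;,\qquad \|\CA(g)\|_U\lesssim\|P\star g\|_{\CC^\gamma}\lesssim\|g\|_{L^p}\;.
\end{equation}
If $g$ is a bounded function of time with values in $\CC^\beta$, the variation of constants formula \cite[Prop.~A.2]{HM}, which is where $\eta>\gamma-2$ enters, states that
\begin{equation}\label{e:duhamel}
\CA(g)=\int_s^tS_{r,t}\,g(r)\,dr\;.
\end{equation}
This allows us to replace a rough source by a bounded one acting slightly later. If $J$ is the response to $Q$, and $I'\subset I$ is an interval lying after the support of $Q$, then $S_{r,t}(\CR J)(r)=(\CR J)(t)$ for $r\in I'$. Hence
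\begin{equation}\label{e:move}
\CA(Q)=\CA\big(|I'|^{-1}1_{I'}\CR J\big)\;.
\end{equation}
The next lemma shows that this operation hardly enlarges the spatial support.

\begin{lemma}\label{l:local}
Let $\rho$ be small, let $\tau=\rho^4$ and let $[a,a+2\tau]\subset I$. Let $J$ be the response to a source $Q\in\CD^{\bar\gamma}(\bar V)$ supported in $[a,a+\tau]\times E$, with $E$ closed. Then on $[a,a+2\tau]\times\T^d$ one has $|\CR J|\lesssim\|Q\|_{\bar\gamma}$. At points with $\dist(x,E)\ge\rho$ one has $|\CR J|\lesssim\tau^3\|Q\|_{\bar\gamma}$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{e:schauder}. For the second, we use the norms of $\CD_a^{\gamma,\eta}$ and $\CD_a^{\bar\gamma,\bar\eta}$ on $(a,a+2\tau]$. Fix an integer $N\ge3/\kappa$, let $E_j$ be the closed $\frac{j\rho}{2N}$-neighbourhood of $E$, and set $Q_0=Q$.

Suppose that $Q_j$ vanishes for $x\notin E_j$. The function $y_j=P\star\CR Q_j$ is bounded by a multiple of $\|Q_j\|$, vanishes at time $a$, and solves the heat equation outside $E_j$. Let $\phi_j(x)$ be a cutoff at scale $\rho$, supported in $E_{j+1}$ and equal to $1$ within distance $\frac\rho{4N}$ of $E_j$. Since $\rho^2/\tau=\tau^{-1/2}$, Gaussian bounds and interior estimates show that $e_j=(1-\phi_j)y_j$ satisfies $\|e_j\|_{\CC^\gamma}\lesssim\tau^3\|Q_j\|$. Outside $E_j$ we have $\CP Q_j=Ly_j$. Therefore both
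\[
J_j=\CP Q_j-Le_j\qquad\text{and}\qquad Q_{j+1}=\Psi J_j
\]
vanish outside $E_{j+1}$, and $\|Q_{j+1}\|\lesssim\tau^\kappa\|Q_j\|$ by \eqref{e:schauder}.

The difference $\tilde J=J-\sum_{j<N}J_j$ solves
\[
\tilde J=\CP(\Psi\tilde J+Q_N)+\sum_{j<N}Le_j\;.
\]
It follows that $\|\tilde J\|\lesssim\tau^3\|Q\|$, and then $|\CR\tilde J|\lesssim\tau^3\|Q\|$ by \eqref{e:schauder}. Since $J=\tilde J$ outside $E_N$, the claim follows.
\end{proof}

\subsection{The zeros of the noise coefficient}

We need to know that the solution spends little time near the zeros of finite order of $\chi$. This follows from a sublevel set estimate of van der Corput type, combined in case (II) with a strong maximum principle.

\begin{lemma}\label{l:sublevel}
Let $\chi$ be smooth on a closed cube and let $m\ge1$. For $\lambda\in(0,1)$, the set
\[
\Sigma_\lambda=\big\{|\chi|\le\lambda^{3^m},\ \mu_m>\lambda\big\}
\]
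has Lebesgue measure $O(\lambda)$.
\end{lemma}

\begin{proof}
Set $\lambda_j=\lambda^{3^{m-j}}\le\lambda$. At a point of $\Sigma_\lambda$, let $j$ be the least order at which some derivative of $\chi$ exceeds $\lambda_j$ in modulus. Then $1\le j\le m$, so the point belongs to one of finitely many sets $\{|g|\le\lambda_j^3,\ |\partial_ig|>\lambda_j\}$, where $g$ is a derivative of $\chi$ of order $j-1$. Cut each line in direction $i$ into $O(1/\lambda_j)$ segments on which $\partial_ig$ varies by at most $\lambda_j/2$. On a segment that meets the set, $g$ is monotone with slope at least $\lambda_j/2$, so the intersection has length at most $4\lambda_j^2$. The set therefore has measure $O(\lambda_j)$.
\end{proof}

\begin{lemma}\label{l:positive}
In case (II) there is $c>0$ such that $\partial_ru_t^{h+rh_T}(x)\ge c$ for all $\|h\|_\CH\le1$, $|r|\le1$ and $(t,x)\in[T/2,T]\times\T^d$.
\end{lemma}

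\begin{proof}
By \eqref{e:duhamel}, the derivative equals $\int_0^{T/4}S_{s,t}(\sigma h_T)(s)\,ds$. The operators $S_{s,t}$ preserve positivity, being derivatives of order-preserving maps. By \eqref{e:ball}, $\sigma h_T$ is non-negative, and it is bounded below on a fixed cylinder. It thus suffices to bound $S_{s,t}v$ from below when $v\ge1_{B_R}$ for a fixed ball $B_R$ of radius $R$, and $t-s\ge T/4$.

Let $\tau\le R^2/4$. Take a Lipschitz function $\phi$ with $1_{B_{R-\sqrt\tau}}\le\phi\le1_{B_R}$ and $\|\phi\|_U\lesssim\tau^{-\eta/2}$. On $B_{R+\sqrt\tau}$ one has $P_\tau\phi\ge2c_0$, with $c_0>0$ depending only on $d$. By \eqref{e:schauder},
\[
\|S_{a,a+\tau}\phi-P_\tau\phi\|_\infty\lesssim\tau^{(\beta-\eta)/2}\;.
\]
For small $\tau$, uniformly in $a$ and $R$, the bound $v\ge1_{B_R}$ therefore implies $S_{a,a+\tau}v\ge c_01_{B_{R+\sqrt\tau}}$. Apply this $N$ times with $\tau=(t-s)/N$. Since $N\sqrt\tau\ge\sqrt{NT}/2$, a sufficiently large fixed $N$ gives $S_{s,t}v\ge c_0^N$ on the whole torus.
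\end{proof}

\subsection{Construction of the compensating shift}

\begin{proof}[Proof of Theorem~\ref{t:RS}]
It remains to verify Assumption~\ref{a:control}. Fix $I=[s,t]\subset[T/2,T]$ and $\|v\|_U\le1$. On $[T/2,T]\times\T^d$ the solution $W$ is bounded, and $u=\scal{\one,W}$ is bounded in $\CC^\beta$. Below, $\chi$, $\sigma$ and $\mu_m$ are evaluated at $(x,u(z))$. We use a parameter $\rho>0$ which is smaller than a small multiple of $|I|$. Implicit constants do not depend on $I$, $v$ or $\rho$, and all exponents are deterministic.

\medskip\noindent\emph{Step 1: controlling the regular part.}
Let $I_0\subset I_1$ be the intervals concentric with $I$ of lengths $|I|/6$ and $|I|/2$. By \eqref{e:duhamel},
\[
S_{s,t}v=\CA(g_0)\;,\qquad g_0(r)=|I_0|^{-1}1_{I_0}(r)S_{s,r}v\;,
\]
and $\|g_0\|_\infty\lesssim|I|^{-2}$ because $\eta>-1$. For $y\in\CC^\gamma$ supported in $I$, write
\[
\Psi Ly=(ay+b\cdot\nabla y)\one+Q[y]\;,\qquad \scal{\one,Q[y]}=0\;.
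\]
This defines bounded matrix fields $a,b_1,\ldots,b_d$. Since $\bar V$ has no degree in $(0,\bar\gamma]$, the function $\scal{\one,\Psi Ly}$ is $\bar\gamma$-H\"older. Consequently $Q[y]$ is a modelled distribution, which is linear and local in $y$. Using Assumption~\ref{a:flat} for the second bound, it satisfies
\begin{equation}\label{e:Q}
\|Q[y]\|_{\bar\gamma}\lesssim\|y\|_{\CC^\gamma}\;,\qquad |Q[y](z)|\lesssim\mu_{m_0}(z)\big(|y(z)|+|\nabla y(z)|\big)\;.
\end{equation}
Lemma~\ref{l:FI} provides $y$ supported in $I_1\times\T^d$ and $k_0$ supported in $I_1\times B$ such that
\[
(\partial_t-\Delta)y=ay+b\cdot\nabla y+g_0+k_0\;,\qquad \|y\|_{\CC^\gamma}+\|k_0\|_\infty\le\Lambda:=e^{C/|I|}\;.
\]
Thus $Ly$ solves \eqref{e:linear} with sources $-Q[y]$ and $g_0+k_0$. It vanishes at time $t$, so
\begin{equation}\label{e:step1}
S_{s,t}v=\CA(Q[y])-\CA(k_0)\;.
\end{equation}

\medskip\noindent\emph{Step 2: the region where $\chi$ is flat.}
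For an integer $m>m_0$ to be chosen, let
\[
\CF=\{z\in I\times\T^d\,:\,\mu_m(z)\le\rho^m\}\;.
\]
Let $\phi$ be a smooth cutoff at parabolic scale $\rho$, equal to $1$ within distance $2\rho$ of $\CF$ and to $0$ at distance greater than $3\rho$. On its support, $(x,u(z))$ is within $O(\rho^\beta)$ of its value at a point of $\CF$. Taylor's formula then gives $\mu_{m_0}\lesssim\rho^{\beta(m-m_0)}$. By \eqref{e:Q},
\[
\|Q[\phi y]\|_{\bar\gamma}\lesssim\rho^{-2}\Lambda\;,\qquad \sup_z|Q[\phi y](z)|\lesssim\rho^{\beta(m-m_0)-1}\Lambda\;.
\]
Now every $Q\in\CD^{\bar\gamma}(\bar V)$ satisfies
\[
\|Q\|_{\bar\gamma/2}\lesssim\|Q\|_{\bar\gamma}^{1-\vartheta}\sup_z|Q(z)|^\vartheta\;,\qquad \vartheta=\frac{\bar\gamma}{2(\bar\gamma+2)}\;.
\]
Indeed, for $|z-z'|\le1$, the component of degree $\alpha\in(-2,0]$ of $Q(z)-\Gamma_{zz'}Q(z')$ is bounded both by $\|Q\|_{\bar\gamma}|z-z'|^{\bar\gamma-\alpha}$ and by a multiple of $\sup|Q|$, and one has $(1-\vartheta)(\bar\gamma-\alpha)\ge\bar\gamma/2-\alpha$. We fix $m$ such that $\vartheta(\beta(m-m_0)-1)\ge3$. Then \eqref{e:Abound} yields
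\begin{equation}\label{e:step2}
\|\CA(Q[\phi y])\|_U\lesssim\rho\Lambda\;.
\end{equation}

\medskip\noindent\emph{Step 3: the remaining singular terms.}
Let $\tau=\rho^4$ and let $(\psi_j)$ be a smooth partition of unity in time at scale $\tau$, with $\psi_j$ supported in $[a_j,a_j+\tau]$ and $a_j=j\tau/2$. Set $Q_j=Q[\psi_j(1-\phi)y]$, so that $\|Q_j\|_{\bar\gamma}\lesssim\tau^{-1}\Lambda$, and let $J_j$ be its response. By \eqref{e:move},
\[
\CA\big(Q[(1-\phi)y]\big)=\CA(g_1)\;,\qquad g_1=\tau^{-1}\sum_j1_{[a_j+\tau,a_j+2\tau]}\CR J_j\;.
\]
At most three terms of this sum are non-zero at any given time. The support of $Q_j$ is at distance at least $2\rho$ from $\CF$, and $\sqrt{2\tau}<\rho$. Hence, if $(r,x)\in\CF$ with $r\in[a_j,a_j+2\tau]$, then $x$ is at distance at least $\rho$ from the spatial projection of that support. Lemma~\ref{l:local} thus gives $|g_1|\lesssim\tau^{-2}\Lambda$ everywhere and $|g_1|\lesssim\tau\Lambda$ on $\CF$. By \eqref{e:ball}, $k_0$ vanishes on $\CF$ for small $\rho$. Setting $g=g_1-k_0$ and using \eqref{e:step1} and \eqref{e:step2}, we have shown that
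\begin{equation}\label{e:step3}
\|S_{s,t}v-\CA(g)\|_U\lesssim\rho\Lambda\;,\qquad \|g\|_\infty\lesssim\rho^{-8}\Lambda\;,\qquad \sup_{\CF}|g|\lesssim\rho\Lambda\;.
\end{equation}

\medskip\noindent\emph{Step 4: dividing by the noise coefficient.}
Let $\lambda=\rho^{m+18p}$ and $D=\{z\in I\times\T^d:(x,u(z))\in\Sigma_\lambda\}$. Suppose for now that
\begin{equation}\label{e:D}
|D|\le\lambda^{1/2}\;.
\end{equation}
Define $k_1=-\chi^{-1}G^{\mathsf T}(GG^{\mathsf T})^{-1}g$ where $|\chi|>\lambda^{3^m}$, and $k_1=0$ elsewhere. Then $\|k_1\|_\infty\lesssim\lambda^{-3^m}\rho^{-8}\Lambda$. The function $g+\sigma k_1$ is equal to $g$ on the set $\{|\chi|\le\lambda^{3^m}\}$, which is contained in $\CF\cup D$, and it vanishes elsewhere. Therefore
\[
\|g+\sigma k_1\|_{L^p}\lesssim\rho\Lambda+\rho^{-8}\lambda^{1/(2p)}\Lambda\lesssim\rho\Lambda\;.
\]
Let $k=(k_1)_{\bar\rho}$ be the mollification of $k_1$ at a parabolic scale $\bar\rho\le\rho$, with a compactly supported kernel. Since $k_1$ is supported within time $2\tau$ of $I_1$, we have $k\in\CK(I)$. The H\"older continuity of $\sigma$ and the bound on $P\star$ in $\CC^{\gamma'}$ give
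\[
\|\sigma k-(\sigma k_1)_{\bar\rho}\|_\infty\lesssim\bar\rho^{\,\beta}\|k_1\|_\infty\;,\qquad
\big\|P\star\big((\sigma k_1)_{\bar\rho}-\sigma k_1\big)\big\|_{\CC^\gamma}\lesssim\bar\rho^{\,\gamma'-\gamma}\|k_1\|_\infty\;.
\]
Moreover $\|k\|_\CK\lesssim\bar\rho^{\,-2(\ell+d+1)}\|k_1\|_\infty$. Take for $\bar\rho$ a sufficiently high fixed power of $\rho$. By \eqref{e:Abound} and \eqref{e:step3}, there is a deterministic $M\ge1$ such that
\[
\|S_{s,t}v+A_{s,t}k\|_U\lesssim\rho\Lambda\;,\qquad \|k\|_\CK\lesssim\rho^{-M}\Lambda\;.
\]
We now choose $\rho=\eps e^{-C'/|I|}$ with $C'$ large. For a suitable constant in the definition of goodness, every $h$ that satisfies \eqref{e:D} is then $(I,\eps)$-good.

\medskip\noindent\emph{Step 5: verification of \eqref{e:D}.}
In case (I), $\chi$ does not depend on $u$, and Lemma~\ref{l:sublevel} gives $|D|\lesssim\lambda$. So \eqref{e:D} holds for every $h$. In case (II), let $D_r$ be the set $D$ for the shift $h+rh_T$. We apply Lemma~\ref{l:sublevel} on a cube containing the range of $(x,u)$. By Lemma~\ref{l:positive} and Fubini's theorem,
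\[
\int_{-1}^1|D_r|\,dr\le c^{-1}|\Sigma_\lambda|\lesssim\lambda\;.
\]
Hence \eqref{e:D} fails only for $r$ in a set of measure $O(\lambda^{1/2})$, which is $O(\eps)$. This is Assumption~\ref{a:control}.
\end{proof}

\section{Application to concrete examples}\label{s:examples}

\subsection{Generalised KPZ equations and the $P(\Phi)_2$ and $\Phi^4_3$ models}

Let $\xi$ be space-time white noise with $n'$ components. We consider \eqref{e:SPDE} in three situations, with all coefficients smooth.
\begin{enumerate}
\item[(a)] $d=1$, $f=f_2(u)(\partial_xu,\partial_xu)+f_1(u)\partial_xu+f_0(u)$, and $\eta=1/4$.
\item[(b)] $d=2$, $f$ is a polynomial in $u$ of degree at most $q\ge1$, $\sigma=\sigma(x)$, and $\eta=-1/(2q)$.
\item[(c)] $d=3$, $f$ is a polynomial in $u$ of degree at most $q=3$, $\sigma=\sigma(x)$, and $\eta=-5/8$.
\end{enumerate}
Solutions are understood in the BPHZ sense. By \cite{BHZ,CH}, the renormalised models built from the mollified noises $\xi_\eps$ converge in probability to an admissible model. By \cite{BCCH}, the solutions associated to these smooth models solve
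\begin{equation}\label{e:renorm}
\partial_tu_\eps=\Delta u_\eps+f(u_\eps,\nabla u_\eps)+c_\eps(x,u_\eps,\nabla u_\eps)+\sigma(x,u_\eps)\xi_\eps\;,
\end{equation}
with deterministic smooth counterterms $c_\eps$. The dependence on $x$ fits into that framework by adding $\cos x_i$ and $\sin x_i$ as components of the system. They solve $\partial_tc=\Delta c+c$ and have polynomial expansions. For $f=-u^3$, $\sigma=\chi(x)$ in $d=3$ and an even mollifier, the counterterm is $(C^{(1)}_\eps\chi^2-C^{(2)}_\eps\chi^4)u$, with the usual diverging constants.

\begin{theorem}\label{t:examples}
In each of the situations (a)--(c), assume that either $n=n'=1$, or $\sigma=\chi(x)G(u)$ with $\chi$ scalar and $G$ everywhere surjective (and constant in (b) and (c)). Then for every $t>0$, the map $u\mapsto\PP_t(u,\cdot)$ is continuous in total variation at every $u_0\in U$ such that $\sigma(\cdot,u_0(\cdot))\not\equiv0$.
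\end{theorem}

\begin{proof}
We check the hypotheses of Theorem~\ref{t:RS}. We use the regularity structure of \cite{BHZ}, with $\deg\Xi=-\frac{d+2}2-\nu$ for a small $\nu>0$. Write $\hat f$ and $\hat\sigma$ for the lifts of $f$ and $\sigma$ given by Taylor expansion in all variables, including $x$.

In case (a), set $N=0$, $Y=0$ and $F(W)=\hat f(W)+\hat\sigma(W)\Xi$. Let $\bar V$ be the sector of all trees that can appear on the right hand side. In cases (b) and (c), take a smooth time cutoff $\varphi$ equal to $1$ on $[-1,2]$ and set
\[
N=\CP(\varphi\hat\sigma\Xi)\;,\qquad Y=\CR N=P\star(\varphi\sigma\xi)\;,\qquad F(W)=\hat f(N+W)\;.
\]
Here $\bar V$ is spanned by the products of a monomial and at most $q$ trees $\CI(\tau)$. The usual Gaussian estimates show that $Y\in\CC([0,1],U)$, and that it is the limit in this space of its mollified versions. In all cases $V=\bar\CT+\CI\bar V$ and $F$ is truncated at degree $\bar\gamma$. We take
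\[
(\gamma,\zeta,\bar\eta)=\big(\tfrac74,\tfrac12-\nu,-\tfrac32-\nu\big)\;,\quad \big(\tfrac98,1,-\tfrac12\big)\;,\quad \big(\tfrac98,\tfrac12-3\nu,-\tfrac{15}8\big)
\]
in cases (a), (b), (c) respectively. For small $\bar\gamma$, Assumption~\ref{a:F} follows from the bounds on products, compositions and derivatives in \cite[Props~6.12, 6.13 and~6.15]{reg}. These apply to $F$ and to its derivatives, which have the same form.

We turn to Assumption~\ref{a:flat}. If $W$ solves \eqref{e:FP}, then $\mathbf u=N+W$ satisfies at each point, up to degree $\gamma$,
\begin{equation}\label{e:coherent}
\mathbf u(z)=\CI\big(\hat f(\mathbf u(z))+\hat\sigma(\mathbf u(z))\Xi\big)+\text{polynomial}\;.
\end{equation}
Expand the argument of $\CI$, and consider a term involving a non-polynomial tree. If the tree has $\Xi$ at its root, then the term contains a derivative of $\sigma=\chi G$ as a factor. Otherwise the tree has a factor $\CI(\tau)$ or $\partial_x\CI(\tau)$, where $\tau$ is non-polynomial and has fewer edges, and the term contains the coefficient of $\CI(\tau)$ in $\mathbf u(z)$ as a factor. Only derivatives of $\sigma$ of order at most $3$ survive the truncation. By induction on the number of edges, all non-polynomial coefficients of $\mathbf u(z)$ are $O(\mu_3)$. The same alternative holds for each non-polynomial term in the derivative of $F$ in a polynomial direction, with one more derivative of $\sigma$. So Assumption~\ref{a:flat} holds with $m_0=4$.

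Next, the counterterm in \eqref{e:renorm} is computed in \cite{BCCH} from the pointwise relation \eqref{e:coherent}. The shift $h$ does not appear in this relation, because $\CI(\one)=0$. For the smooth models, \eqref{e:FP} is therefore equivalent to \eqref{e:renorm} with $\xi_\eps+h$ in place of $\xi_\eps$ and the same $c_\eps$. In particular, the approximate solution with noise $\xi$ and shift $h_\eps$ equals the one with noise $\xi+h$ and no shift. The laws of $\xi$ and $\xi+h$ are equivalent, so the models converge in probability for both. Solutions depend continuously on the model, on $Y$ and on $h\in\CC^1$ up to blow-up, whence
\[
\Phi_{0,t}(u,h,\xi)=\Phi_{0,t}(u,0,\xi+h)\quad\text{almost surely.}
\]
Assumption~\ref{a:shift} now follows from the Cameron--Martin theorem.

Finally, if $n=n'=1$, then we are in case (I) in situations (b) and (c). In situation (a), the scalar equation \eqref{e:renorm}, with or without a shift, satisfies the comparison principle for smooth initial data. This property passes to all data in $U$, and then to the limit $\eps\to0$. We are therefore in case (II).
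\end{proof}

\subsection{Sharpness}\label{s:sharp}

\begin{corollary}
In the setting of Theorem~\ref{t:examples} with $\sigma=\chi(x)G(u)$ and $G$ surjective, $\PP_t$ is strong Feller for every $t>0$ if and only if $\chi\not\equiv0$. In that case the probability of blow-up before time $t$ is continuous in the initial condition, and distinct ergodic invariant measures have disjoint supports.
\end{corollary}

\begin{proof}
Sufficiency is Theorem~\ref{t:examples}. The last two claims follow by applying $\PP_t$ to $1_{\{\dagger\}}$, and from the general theory of strong Feller semigroups \cite{DZ}. If $\chi\equiv0$, then the flow is deterministic. Given $u\neq\bar u$ and $t$ small, the solutions started on the segment $[u,\bar u]$ survive up to time $t$, and $\Phi_{0,t}(u,0)\neq\Phi_{0,t}(\bar u,0)$. Applying $\PP_t$ to the indicator of $\{\Phi_{0,t}(u,0)\}$ gives a non-constant $\{0,1\}$-valued function on this segment, which cannot be continuous.
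\end{proof}

\begin{remark}
For the multiplicative heat equation $\partial_tu=\partial_x^2u+u\xi$, Theorem~\ref{t:examples} gives continuity in total variation at every $u_0\neq0$, including those that change sign or vanish on an interval. Continuity fails at $0$. Indeed $\PP_t(0,\{0\})=1$, while for $u_0\neq0$ the quantity $\PP_t(cu_0,\{0\})$ is independent of $c\neq0$ by linearity, and is smaller than $1$ for small $t$.
\end{remark}

\appendix

\section{Null controls for bounded coefficients}

The following result is due to Fursikov, Imanuvilov and Yamamoto \cite{FI,IY} in the case of scalar equations on Euclidean domains. We give their argument for systems on the torus.

\begin{lemma}\label{l:FI}
Let $B\subset\T^d$ be a ball, let $1<\gamma<2$ and $T\le1$, and let $a,b_1,\ldots,b_d$ be measurable matrix fields bounded by $R$. For every bounded $g$ supported in $[T/3,2T/3]\times\T^d$, there are $y$ supported in $[0,T]\times\T^d$ and $k$ supported in $[0,T]\times B$ such that, on $\R\times\T^d$,
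\[
(\partial_t-\Delta)y=ay+b\cdot\nabla y+g+k\;,\qquad \|y\|_{\CC^\gamma}+\|k\|_\infty\le e^{C/T}\|g\|_\infty\;.
\]
The constant $C$ depends only on $B$, $\gamma$, $R$ and the dimensions.
\end{lemma}

\begin{proof}
Take a ball $B_0\Subset B$ and a smooth function $\psi$ on $\T^d$ all of whose critical points lie in $B_0$. (Move those of a Morse function by a diffeomorphism.) For $\lambda,s\ge1$, set
\[
\vartheta=\frac{sT}{t(T-t)}\;,\qquad w=\vartheta\big(2e^{\lambda\|\psi\|_\infty}-e^{\lambda\psi}\big)\;,\qquad \mu=\vartheta e^{\lambda\psi}\;.
\]
Then $\vartheta\ge4s$, $|\vartheta'|\le\vartheta^2/s$ and $|\vartheta''|\lesssim\vartheta^3/s^2$. Norms and integrals below are those of $L^2((0,T)\times\T^d)$.

Let $\phi$ be smooth and $v=e^{-w}\phi$. Then $e^{-w}(\partial_t+\Delta)\phi=D_+v+D_-v$, where $D_+=\Delta+|\nabla w|^2+w_t$ and $D_-=\partial_t+2\nabla w\cdot\nabla+\Delta w$. Integration by parts gives
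\begin{align*}
2\scal{D_+v,D_-v}&=\int-4\nabla^2w(\nabla v,\nabla v)+\big(\Delta^2w-4\nabla^2w(\nabla w,\nabla w)-w_{tt}-4\nabla w\cdot\nabla w_t\big)v^2\;,\\
\int\mu|\nabla v|^2&=\int-\mu vD_+v+\big(\mu|\nabla w|^2+\mu w_t+\tfrac12\Delta\mu\big)v^2\;.
\end{align*}
Here $\nabla w=-\lambda\mu\nabla\psi$ and $-\nabla^2w=\mu(\lambda^2\nabla\psi\otimes\nabla\psi+\lambda\nabla^2\psi)$. The gradient term in the first identity is thus at least $-C\lambda\int\mu|\nabla v|^2$, which we bound using the second identity and $\|D_+v\|^2$. This yields
\[
\|D_+v+D_-v\|^2\ge\int\big((4\lambda^4|\nabla\psi|^4-C\lambda^3)\mu^3-C_\lambda s^{-1}\vartheta^3\big)v^2\;.
\]
Fixing $\lambda$ large, we obtain the Carleman estimate, uniformly over all large $s$:
\[
\|\vartheta^{3/2}e^{-w}\phi\|^2\lesssim\|e^{-w}(\partial_t+\Delta)\phi\|^2+\|1_{B_0}\vartheta^{3/2}e^{-w}\phi\|^2\;.
\]

Write $\|f\|_*=\|\vartheta^{-3/2}e^wf\|$ and apply the Riesz representation theorem to $\phi\mapsto\int f\phi$, for the Hilbert norm on the right hand side. We get $\hat y$ and $\hat k$, linear in $f$, with $\hat k$ supported in $\bar B_0$, such that
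\[
(\partial_t-\Delta)\hat y=f+\hat k\;,\qquad \|e^w\hat y\|+\|\hat k\|_*\lesssim\|f\|_*\;.
\]
Since $\phi$ is free at times $0$ and $T$, the equation holds on $\R\times\T^d$ after extension by zero. Testing it against $\vartheta^{-2}e^{2w}\hat y$, first with $\vartheta$ truncated at a large level, gives $\|\vartheta^{-1}e^w\nabla\hat y\|\lesssim\|f\|_*$. Applying this to each component, we find
\[
\|a\hat y+b\cdot\nabla\hat y\|_*\lesssim s^{-1/2}\|f\|_*\;.
\]
For a large fixed $s$, we can therefore solve $f=g+a\hat y+b\cdot\nabla\hat y$ by a Neumann series. Since $w\lesssim1/T$ on the support of $g$, the solution satisfies $\|\hat y\|\le e^{C/T}\|g\|_\infty$.

Outside $\bar B_0$, the function $\hat y$ solves the equation with the bounded source $g$. Interior $L^p$ estimates then bound it in $\CC^\gamma$ by $e^{C/T}\|g\|_\infty$ at any fixed distance from $\bar B_0$. Take $\varphi\in C_c^\infty(B)$ equal to $1$ near $\bar B_0$ and set $y=(1-\varphi)\hat y$. The corresponding $k$ is the sum of $-\varphi g$ and of terms in $\hat y$ and $\nabla\hat y$ supported in the support of $\nabla\varphi$, so it satisfies the required bound.
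\end{proof}

\end{document}
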